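\documentclass{amsart}
\title[Fatou-Bieberbach domains]{Fatou-Bieberbach domains in the complement of an algebraic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\kb}{\overline{\kappa}}

\begin{document}

\begin{abstract}
We prove that a smooth irreducible curve in $\PP^1\times\PP^1$ is avoided by a Fatou-Bieberbach domain if and only if its genus is at most one. More generally, every irreducible anticanonical curve on a rational surface other than $\PP^2$ is avoided by such a domain, and no surface of positive logarithmic Kodaira dimension contains one.
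\end{abstract}

\maketitle

\section{Introduction}

By a Fatou-Bieberbach domain in a complex surface we mean a proper open subset biholomorphic to $\CC^2$. The classical examples are basins of attraction of automorphisms of $\CC^2$, and their systematic study goes back to Rosay and Rudin \cite{ro-ru}. A basic problem is to decide which curves such a domain can avoid. In $\CC^2$ three lines are too many, by a theorem of Green \cite{gr}, whereas one line is not:

\begin{theorem}\label{oneline}
There is an open subset of $\CC^*\times\CC$ biholomorphic to $\CC^2$.
\end{theorem}

Examples were given by Kodaira \cite{ko}, by Nishimura \cite{ni} and in \cite{ro-ru}. Rosay and Rudin asked whether the two lines $\{zw=0\}$ can be avoided. With this question in mind, Vivas \cite{vi} realized Theorem \ref{oneline} by the basin of an automorphism tangent to the identity, along a degenerate characteristic direction.

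In $\PP^1\times\PP^1$, the complement of $\{zw\neq 0\}$ consists of four rulings, which form an anticanonical curve. The question is thus a borderline case of a general one: \emph{which algebraic surfaces $S\setminus C$ contain a Fatou-Bieberbach domain?} To state what is known we need a definition.

\begin{defin}
Write a smooth quasi-projective surface as $U=X\setminus\Delta$, with $X$ smooth and projective and $\Delta$ a divisor with simple normal crossings. A \textit{logarithmic $m$-form} on $U$ is a section of $m(K_X+\Delta)$. The \textit{logarithmic Kodaira dimension} $\kb(U)\in\{-\infty,0,1,2\}$ is the Iitaka dimension of $K_X+\Delta$. Neither notion depends on $X$; see \cite{ii}.
\end{defin}

Kodaira \cite{ko} showed that a compact surface containing a Fatou-Bieberbach domain has no pluricanonical forms. For open surfaces we have the following theorem of Carlson and Griffiths \cite{ca-gr}, in the form due to Sakai \cite{sa}.

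\begin{theorem}\label{generaltype}
If $\kb(U)=2$, the Jacobian of every holomorphic map $\CC^2\to U$ vanishes identically.
\end{theorem}

This fails when $\kb(U)$ is $0$ or $1$. Buzzard and Lu \cite{bu-lu1,bu-lu2} found holomorphic maps of generic rank two from $\CC^2$ into the complement of a smooth plane cubic, and into the complement of any double section of $\CC\times\PP^1$. Their maps are not injective. The usual source of injective maps is the density property (see Varolin \cite{va} and Huang, Kutzschebauch and Rong \cite{hkr}), which asks for a very large group of automorphisms. In this paper we prove:

\begin{theorem}\label{existence}
Let $S$ be a smooth projective rational surface other than $\PP^2$, and let $C\in|-K_S|$ be a reduced and irreducible curve. Then there is an injective holomorphic map $\CC^*\times\CC\to S\setminus C$. In particular, some Fatou-Bieberbach domain in $S$ avoids $C$.
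\end{theorem}

If $C$ is smooth or nodal, then $\kb(S\setminus C)=0$. So Kodaira's theorem does not extend to logarithmic forms. Our second result shows that it fails only in this borderline case.

\begin{theorem}\label{nonexistence}
If $U$ is a smooth quasi-projective surface with $\kb(U)\geq 1$, there is no injective holomorphic map $\CC^2\to U$.
\end{theorem}

Together they settle the problem for smooth curves in the quadric.

\begin{theorem}\label{quadric}
A smooth irreducible curve $C\subset\PP^1\times\PP^1$ is avoided by a Fatou-Bieberbach domain if and only if its genus is $0$ or $1$.
\end{theorem}

Two cases remain outside our results. We do not decide the question of Rosay and Rudin itself: their curve is reducible, although every irreducible curve in its linear system is covered by Theorem \ref{existence}. Nor do we decide whether a smooth or nodal cubic in $\PP^2$ can be avoided. For these we only obtain a map that meets the cubic in at most one point (Corollary \ref{cubic}).

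The domains of Theorem \ref{existence} are obtained by transporting the domain of Theorem \ref{oneline}, and no automorphism of $S\setminus C$ is used. The steps are the following.

\begin{enumerate}
\item We describe the complement of a bisection in a ruled surface, and introduce an affine surface $Z$ contained in the complement of every nodal anticanonical curve of a Hirzebruch surface.
\item We embed $\CC^*\times\CC$ in $Z$, using the monodromy of a linear differential equation.
\item We embed $Z$ in the complement of any smooth anticanonical curve of a Hirzebruch surface, using a linear $q$-difference equation.
\item We reduce Theorem \ref{existence} to Hirzebruch surfaces and compose the embeddings.
\end{enumerate}

The map in Step 2 is a known one. It is the Riemann-Hilbert map for the third Painlev\'e equation of type $D_8$, see van der Put and Saito \cite{pu-sa}, and we reprove the property that we need. The Riemann-Hilbert maps of Painlev\'e theory identify Okamoto's spaces with affine cubic surfaces \cite{iis}. The existence of Fatou-Bieberbach domains in some such cubics is therefore implicit in that literature, although we have not seen it remarked. Step 3 rests on Birkhoff's idea \cite{bi} of attaching data on an elliptic curve to a $q$-difference equation; see Ramis, Sauloy and Zhang \cite{rsz}. Its closest precedent is the work of Joshi and Roffelsen \cite{jo-ro1,jo-ro2}, who proved that the Riemann-Hilbert maps of certain $q$-Painlev\'e equations are bijections onto explicit algebraic surfaces. What we add is that every smooth anticanonical complement in a Hirzebruch surface occurs as a target, and that $Z$ occurs as a source, so that Steps 2 and 3 can be composed.

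Sections \ref{sec:bisection} to \ref{sec:domain} carry out the four steps. Section \ref{sec:kodaira}, which is independent of them, proves Theorem \ref{nonexistence} by applying Koebe's theorem on the fibers of the Iitaka fibration. Theorem \ref{quadric} is deduced in Section \ref{sec:quadric}.

\section{The complement of a bisection}\label{sec:bisection}

Let $B$ be $\CC$ or $\PP^1$, let $\pi:C\to B$ be a finite map of degree two from a smooth curve, and let $L$ be a line bundle on $C$. We regard the fibers of $\pi$ as divisors of degree two. Define $U(C,\pi,L)$ as the set of pairs $(D,[\lambda])$, where $D$ is a fiber of $\pi$, $\lambda$ is a nowhere vanishing section of $L|_D$, and the brackets mean that $\lambda$ is taken up to a constant factor. If $D$ is a double point, $\lambda$ is a $1$-jet.

This set is open in the bundle of lines of the rank two bundle $\pi_*L$, so it is a complex surface. It does not change when $L$ is multiplied by a line bundle pulled back from $B$.

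\begin{lemma}\label{model}
Let $\pi:S\to B$ be an algebraic $\PP^1$-bundle, and let $C\subset S$ be a smooth irreducible curve which meets each fiber with multiplicity two. Then $S\setminus C\cong U(C,\pi,L)$ for some line bundle $L$ on $C$.
\end{lemma}

\begin{proof}
Take a line bundle $\mathcal O(1)$ on $S$ of degree one on the fibers, and let $L$ be its restriction to $C$. A linear form on $\PP^1$ is determined by its restriction to a divisor of degree two, and this restriction is arbitrary. Hence $\pi_*\mathcal O(1)\cong\pi_*L$. Sending a linear form to its zero identifies the lines in $\pi_*\mathcal O(1)$ with the points of $S$. The zero lies outside $C$ exactly when the form vanishes nowhere on the corresponding fiber of $C$.
\end{proof}

The surface that links our two embeddings is
\begin{equation}\label{defZ}
Z=\{(y,[a_1:a_2])\in\CC\times\PP^1 : Q\neq 0\},\qquad Q=a_1^2+ya_1a_2+a_2^2 .
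\end{equation}
The curve $\{Q=0\}$ is a copy of $\CC^*$ with coordinate $s=a_1/a_2$, on which $y=-s-1/s$.

\begin{defin}
A \textit{marked matrix} is a triple $(M,\ell_\infty,\ell_0)$, where $M$ is an automorphism of determinant one of a two-dimensional vector space, and $\ell_\infty,\ell_0$ are lines, possibly equal, neither of which is invariant under $M$.
\end{defin}

\begin{lemma}\label{marked}
The points of $Z$ correspond bijectively to the isomorphism classes of marked matrices. A holomorphic family of marked matrices gives a holomorphic map to $Z$.
\end{lemma}

\begin{proof}
Let $v$ span $\ell_\infty$. In the basis $(v,Mv)$ we have $M=\left(\begin{smallmatrix}0&-1\\1&y\end{smallmatrix}\right)$ with $y=\tr M$. If $\ell_0$ is spanned by $a=(a_1,a_2)$, then $\det(a,Ma)=Q$. So $\ell_0$ is not invariant if and only if $Q\neq0$. The point $(y,[a_1:a_2])$ does not depend on the choice of $v$.
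\end{proof}

\begin{remark}
The functions $a_1/a_2$ and $Q/(a_1a_2)$ identify $Z\setminus\{a_1a_2=0\}$ with $\{zw\neq0\}$. Thus $Z$ is the surface of Rosay and Rudin with two disjoint copies of $\CC$ added.
\end{remark}

\section{From one line to a nodal curve}\label{sec:ode}

For $(z,w)\in\CC^*\times\CC$ we consider the differential equation
\begin{equation}\label{ode}
x\frac{d\psi}{dx}=\mathcal A(x)\psi,\qquad
\mathcal A(x)=\begin{pmatrix} w & x+z\\ 1+\frac{1}{zx} & -w\end{pmatrix}.
\end{equation}
Its solutions are holomorphic maps from the universal cover of $\CC^*$ to $\CC^2$. The monodromy $(M\psi)(x)=\psi(e^{2\pi i}x)$ acts on them with determinant one, because $\tr\mathcal A=0$. We write $x=\xi^2$ and $\Xi=\diag(\xi^{1/2},\xi^{-1/2})$.

\begin{lemma}\label{decay}
Equation \eqref{ode} has a unique solution $\psi_\infty$ such that
\begin{equation}\label{asym}
\psi_\infty=e^{-2\xi}\,\Xi\left(\begin{pmatrix}1\\-1\end{pmatrix}+O\Big(\frac1\xi\Big)\right)
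\quad\text{as }\xi\to\infty,\ |\arg\xi|\leq\pi .
\end{equation}
It depends holomorphically on $(z,w)$.
\end{lemma}

\begin{proof}
Let $P=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and $T=(2w-\frac12)\diag(1,-1)$. The substitution $\psi=\Xi\Phi$ turns \eqref{ode} into
\[
\frac{d\Phi}{d\xi}=\Big(2P+\frac{T}{\xi}+O(\xi^{-2})\Big)\Phi .
\]
Since $PT=-TP$, the further substitution $\Phi=e^{-2\xi}\big(\Id-\frac{PT}{4\xi}\big)\phi$ removes the term in $1/\xi$. We are left with
\[
\frac{d\phi}{d\xi}=(2P+2+R(\xi))\phi ,
\]
where $R=O(\xi^{-2})$ locally uniformly in $(z,w)$. The matrix $2P+2$ has eigenvalues $0$ and $4$, and it kills $e=(1,-1)$. We solve
\[
\phi(\xi)=e-\int_\xi^\infty e^{(2P+2)(\xi-s)}R(s)\phi(s)\,ds
\]
on $\{|\xi|\geq\xi_0,\ |\arg\xi|\leq\pi\}$. The path of integration moves vertically away from the real axis for a distance $|\xi|$, and then horizontally to the right. Along it $|s|\geq|\xi|$ and $\operatorname{Re}s\geq\operatorname{Re}\xi$, so the exponential factor is bounded, and $\int|s|^{-2}|ds|=O(1/|\xi|)$. For large $\xi_0$ the integral operator is therefore a contraction on bounded holomorphic maps. Its fixed point is holomorphic in $(z,w)$ and equals $e+O(1/\xi)$. This gives \eqref{asym}.

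By \eqref{asym} at $\arg\xi=\pi$, the solution $M\psi_\infty$ grows exponentially along the positive axis. So the solutions that decay there are the multiples of $\psi_\infty$, which proves uniqueness.
\end{proof}

The proof also shows that $\psi_\infty$ is not an eigenvector of $M$. For the other end, put $K=\left(\begin{smallmatrix}0&-z\\1&0\end{smallmatrix}\right)$. Then $K\mathcal A(1/x)K^{-1}=-\mathcal A(x)$, so
\[
\psi_0(x)=K\psi_\infty(1/x)
\]
is again a solution.  It is not an eigenvector of $M$ either. Hence $(M,\CC\psi_\infty,\CC\psi_0)$ is a marked matrix, and Lemma \ref{marked} gives a holomorphic map $\Theta:\CC^*\times\CC\to Z$.

\begin{proposition}\label{step2}
The map $\Theta$ is injective.
\end{proposition}

\begin{proof}
Suppose that $\Theta(z,w)=\Theta(z',w')$, and use primes for the second equation. There is an isomorphism between the two spaces of solutions which commutes with the monodromy and respects both lines. It is given by $\psi\mapsto G\psi$, with $G$ holomorphic, invertible and single-valued on $\CC^*$. We normalize it so that $G\psi_\infty=\psi'_\infty$. Then also $G\,M\psi_\infty=M'\psi'_\infty$.

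For $-\pi\leq\arg\xi\leq0$, which covers all large $x$, formula \eqref{asym} applies to both $\psi_\infty$ and $M\psi_\infty$. It gives
\[
(\psi_\infty,M\psi_\infty)=\Xi\left(\begin{pmatrix}1&i\\-1&i\end{pmatrix}+O\Big(\frac1\xi\Big)\right)\diag(e^{-2\xi},e^{2\xi}),
\]
and the same with primes. Therefore
\[
G=\Xi\,\big(\Id+O(1/\xi)\big)\,\Xi^{-1}
=\begin{pmatrix}1+O(\xi^{-1})&O(1)\\O(\xi^{-2})&1+O(\xi^{-1})\end{pmatrix}.
\]
So $G$ is holomorphic at $\infty$, where it is upper triangular with diagonal entries $1$.

The matrix $K'^{-1}G(1/x)K$ is single-valued and sends $\psi_\infty$ to a multiple of $\psi'_\infty$, so the same estimate applies to it. Since $K$ and $K'$ are antidiagonal, $G$ is holomorphic at $0$ and $G(0)$ is lower triangular. By Liouville's theorem $G$ is constant, hence $G=\Id$. The two equations then have the same solutions, and $(z,w)=(z',w')$.
\end{proof}

\section{From a nodal curve to an elliptic curve}\label{sec:q}

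Fix $q$ with $0<|q|<1$ and let $E=\CC^*/q^{\ZZ}$. For a monomial $\chi=cx^{-d}$ we denote by $\mathcal O[\chi]$ the line bundle on $E$ whose sections satisfy $f(qx)=\chi(x)f(x)$. It has degree $d$, every line bundle on $E$ is of this form, and $\mathcal O[c]$ is trivial if and only if $c\in q^{\ZZ}$.

Fix also $t$ with $|t|>1$, and let $\delta(x)$ be either $1$ or $x$. We set
\begin{equation}\label{HL}
H=\mathcal O[tx^{-2}],\qquad L=\mathcal O[\delta/t],
\end{equation}
and we let $\pi:E\to\PP^1$ be the double cover whose fibers are the divisors of the sections of $H$. The goal of this section is:

\begin{proposition}\label{step3}
There is an injective holomorphic map $Z\to U(E,\pi,L)$.
\end{proposition}

\begin{defin}
A $2\times2$ matrix $A(x)=xA_1+A_0+x^{-1}A_{-1}$ is \textit{admissible} if
\[
\det A(x)=\delta(x),\qquad \tr A_1=1,\qquad \tr A_{-1}=t .
\]
\end{defin}

We first attach a point of $U(E,\pi,L)$ to each admissible matrix. After that we parametrize admissible matrices by $Z$.

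\begin{lemma}\label{qsolutions}
Let $A$ be admissible. There are holomorphic maps $\psi_0:\CC\to\CC^2\setminus\{0\}$ and $\psi_\infty:\PP^1\setminus\{0\}\to\CC^2\setminus\{0\}$ such that
\begin{equation}\label{qeq}
A(x)\psi_0(x)=\frac{x\delta(x)}{t}\,\psi_0(qx),\qquad A(x)\psi_\infty(x)=x\,\psi_\infty(qx).
\end{equation}
Each is unique up to a constant factor. They can be chosen, locally, to depend holomorphically on $A$.
\end{lemma}

\begin{proof}
The first equation reads $\psi_0(x)=R(x)\psi_0(qx)$, where $R(x)=\frac xt\operatorname{adj}A(x)$ is a polynomial. The coefficient of $x^{-2}$ in $\det A$ is $\det A_{-1}$, so it vanishes. Thus $R(0)$ has trace $1$ and determinant $0$, that is, it is a projection of rank one. Let $v$ span its image, and put
\[
\psi_0(x)=\lim_{n\to\infty}R(x)R(qx)\cdots R(q^nx)\,v .
\]
In a norm with $\|R(0)\|=1$ we have $\|R(q^nx)\|\leq1+O(|q|^n)$ and $R(q^nx)v=v+O(|q|^n)$. So the limit exists, locally uniformly in $x$ and $A$. It solves the equation, and $\psi_0(0)=v$. It has no zeros, because $R(x)$ is invertible for $x\neq0$. Any solution holomorphic at $0$ has its value at $0$ in the image of $R(0)$, and is given by the same limit.

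The second equation reads $\psi_\infty(x)=R_\infty(x/q)\psi_\infty(x/q)$, where $R_\infty=A(x)/x$ is a polynomial in $1/x$. Its value $A_1$ at infinity is a projection of rank one, and we argue in the same way.
\end{proof}

Let $W=\det(\psi_0,\psi_\infty)$. By \eqref{qeq} we have $W(qx)=tx^{-2}W(x)$, so $W$ is a section of $H$. Modulo $W$ the two vectors are proportional:
\[
\psi_\infty\equiv\lambda\psi_0 \pmod W .
\]
Here $\lambda$ is given locally by the quotient of corresponding components, and it does not vanish on $\{W=0\}$. By \eqref{qeq} again, $\lambda(qx)\equiv\frac{\delta(x)}{t}\lambda(x)$.

We claim that $W\not\equiv0$. Otherwise $\lambda$ would be a nowhere vanishing section of $L$ on all of $E$. This forces $\delta=1$, $t^{-1}=q^k$ and $\lambda=cx^k$, where $k>0$ since $|t|>1$. But then the entire map $\psi_0=c^{-1}x^{-k}\psi_\infty$ would tend to zero at infinity, which is impossible.

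So the divisor $D$ of $W$ is a fiber of $\pi$, and $\lambda$ is a nowhere vanishing section of $L|_D$. We define
\[
\Upsilon(A)=(D,[\lambda])\in U(E,\pi,L).
\]
This point does not depend on the normalization of $\psi_0$ and $\psi_\infty$, and it is unchanged when $A$ is conjugated by a constant matrix. By Lemma \ref{qsolutions} it varies holomorphically with $A$.

\begin{lemma}\label{birkhoff}
If $\Upsilon(A)=\Upsilon(A')$, then $A$ and $A'$ are conjugate by a constant matrix.
\end{lemma}

\begin{proof}
Multiplying $\psi'_0$ and $\psi'_\infty$ by suitable constants, we may assume that $W'=W$ and $\lambda'\equiv\lambda\pmod W$. Let
\[
G=(\psi_0',\psi'_\infty)(\psi_0,\psi_\infty)^{-1}.
\]
Then $\det G=1$, and \eqref{qeq} gives
\begin{equation}\label{gauge}
G(qx)A(x)=A'(x)G(x).
\end{equation}
Near a zero of $W$ we can write $\psi_\infty=\lambda\psi_0+We$ and $\psi'_\infty=\lambda\psi'_0+We'$, with the same holomorphic function $\lambda$ and with holomorphic $e,e'$. Then $\det(\psi_0,e)=1$ and $G=(\psi_0',e')(\psi_0,e)^{-1}$. So $G$ is holomorphic on $\CC^*$.

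Next we show that $G$ is bounded near $0$. Complete $\psi_0$ and $\psi_0'$ to holomorphic frames $T,T'$ of determinant one near $0$. By \eqref{qeq},
\[
T(qx)^{-1}A(x)T(x)=\begin{pmatrix}x\delta/t&u\\0&t/x\end{pmatrix},\qquad
T'^{-1}GT=\begin{pmatrix}1&g\\0&1\end{pmatrix},
\]
where $u=O(1/x)$. For $A'$ the first formula holds with some $u'=O(1/x)$. The upper right entry of \eqref{gauge} now gives
\[
g(qx)=\frac{x^2\delta(x)}{t^2}\,g(x)+\frac xt\,(u'-u).
\]
Hence $|g(qx)|\leq\frac12|g(x)|+O(1)$ for small $x$. Iterating from a fixed annulus, we see that $g$ is bounded near $0$.

Near $\infty$ we complete $\psi_\infty$ and $\psi'_\infty$ instead. The diagonal entries become $x$ and $\delta/x$, and $u,u'=O(x)$. We obtain
\[
g(x)=\frac{\delta(x)}{x^2}\,g(qx)+\frac{u-u'}{x},
\]
so $g$ is bounded near $\infty$ as well. Therefore $G$ is constant, and \eqref{gauge} says that $A'=GAG^{-1}$.
\end{proof}

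\begin{proof}[Proof of Proposition \ref{step3}]
By Lemma \ref{birkhoff} it is enough to assign to each point of $Z$ a conjugacy class of admissible matrices, injectively and with local holomorphic representatives.

\smallskip
\noindent\textit{The case $\delta=1$.} Let $(M,\ell_\infty,\ell_0)$ be a marked matrix. For $j\in\{0,\infty\}$ let $v_j$ span $\ell_j$, and define
\[
N_j(v)=\frac{\det(v_j,v)}{\det(v_j,Mv_j)}\,v_j .
\]
This is the unique nilpotent map with image $\ell_j$ and $\tr(MN_j)=1$. The matrix
\[
A(x)=(\Id+xN_\infty)\,M\,(\Id+tx^{-1}N_0)
\]
has determinant one, with $A_1=N_\infty M$ and $A_{-1}=tMN_0$. So it is admissible.

Suppose that two marked matrices give conjugate matrices $A$. After a conjugation we may assume that they give the same $A$. They have the same lines, since $\ell_\infty$ is the image of $A_1$ and $\ell_0$ is the kernel of $A_{-1}$. Hence $N'_\infty=\alpha N_\infty$ and $N_0'=\beta N_0$ for some constants $\alpha,\beta$, and
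\[
M'=\big(\Id+(1-\alpha)xN_\infty\big)\,M\,\big(\Id+(1-\beta)tx^{-1}N_0\big).
\]
The left side does not depend on $x$. So $\alpha=\beta=1$ and $M'=M$.

\smallskip
\noindent\textit{The case $\delta=x$.} Choose $k$ with $k^2t=1$. In the notation of \eqref{defZ}, put
\[
p=a_1,\qquad r=\frac{ka_2}{Q},\qquad b=\frac{a_1+ya_2}{Q},\qquad c=\frac{ya_1+a_2}{k}.
\]
These satisfy
\begin{equation}\label{recover}
1-cr=\frac{a_1^2}{Q},\qquad \frac{pr}{k}=\frac{a_1a_2}{Q},\qquad 1-bp=\frac{a_2^2}{Q},\qquad y=kbc-\frac{pr}{k}.
\end{equation}
Define
\[
A(x)=\begin{pmatrix}1&0\\-p&1\end{pmatrix}
\begin{pmatrix}x+bc-tpr+t/x&b+tr/x\\c+tp/x&1+tpr/x\end{pmatrix}.
\]
Expanding, we find
\[
\det A=x+\frac tx\big[(1-bp)(1-cr)-tp^2r^2\big],\quad
A_1=\begin{pmatrix}1&0\\-p&0\end{pmatrix},\quad
A_{-1}=t\begin{pmatrix}1&r\\0&0\end{pmatrix}.
\]
The bracket vanishes by \eqref{recover}, so $A$ is admissible. Multiplying $(a_1,a_2)$ by $s$ conjugates $A$ by $\diag(1,s)$. Thus the conjugacy class depends only on the point of $Z$.

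A conjugation between two such matrices preserves the kernel of $A_1$ and the image of $A_{-1}$, which are the coordinate axes. So it is diagonal, and after rescaling $(a_1,a_2)$ the two matrices are equal. Then $p,r,b,c$ agree, and \eqref{recover} shows that the two points of $Z$ are the same.
\end{proof}

\section{Construction of the domain}\label{sec:domain}

\begin{proof}[Proof of Theorem \ref{existence}]
Since $S$ is rational and is not $\PP^2$, there is a birational morphism $\phi:S\to S'$ onto a Hirzebruch surface. The curve $C$ has arithmetic genus one, so it is not contracted, and $C'=\phi(C)$ is an irreducible anticanonical curve. We have
\[
C=\phi^*C'-\sum n_jE_j ,
\]
where the $E_j$ are all the exceptional curves and $n_j>0$. As $C$ is effective, every $E_j$ is mapped into $C'$. Hence $S'\setminus C'$ is isomorphic to an open subset of $S\setminus C$. We may therefore assume that $S$ has a $\PP^1$-bundle structure $\pi:S\to\PP^1$. The curve $C$ meets each fiber with multiplicity two, and it is smooth, nodal or cuspidal.

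\smallskip
\noindent\textit{The singular cases.} The fiber through the singular point meets $C$ nowhere else. We take it to be $\pi^{-1}(\infty)$ and remove it. What remains of $C$ is a smooth double cover of $\CC$, isomorphic to $\CC$ if the point is a cusp and to $\CC^*$ if it is a node. Up to affine changes of coordinates the cover is $s\mapsto s^2$ in the first case and $s\mapsto -s-1/s$ in the second. All line bundles on $\CC$ and $\CC^*$ are trivial. So by Lemma \ref{model} the surface $S\setminus(C\cup\pi^{-1}(\infty))$ depends only on this cover.

For a cusp it is $\{(y,[a_1:a_2]):a_1^2\neq ya_2^2\}$, whose open subset $\{a_2\neq0\}$ is isomorphic to $\CC^*\times\CC$. For a node it is $Z$, and Proposition \ref{step2} applies.

\smallskip
\noindent\textit{The smooth case.} Write $C=\CC^*/q^{\ZZ}$ and $S\setminus C\cong U(C,\pi,L)$, and let $H=\pi^*\mathcal O(1)$ on $C$. Multiplying $L$ by a power of $H$, we may assume that its degree is $0$ or $-1$. Recall that the translations of $C$ fix each line bundle of degree zero, and act transitively on the line bundles of any given nonzero degree.

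If $\deg L=0$, choose $t$ with $|t|>1$ and $L\cong\mathcal O[1/t]$. After a translation, $H\cong\mathcal O[tx^{-2}]$. If $\deg L=-1$, choose $t$ with $|t|>1$ and $H\otimes L^2\cong\mathcal O[1/t]$. After a translation, $L\cong\mathcal O[x/t]$, and then again $H\cong\mathcal O[tx^{-2}]$. In both cases we are in the situation of \eqref{HL}. Propositions \ref{step2} and \ref{step3} give injective holomorphic maps
\[
\CC^*\times\CC\longrightarrow Z\longrightarrow S\setminus C .
\]

An injective holomorphic map between surfaces is biholomorphic onto an open set. So in every case the image of the domain of Theorem \ref{oneline} is a Fatou-Bieberbach domain that avoids $C$.
\end{proof}

\begin{corollary}\label{cubic}
Let $C\subset\PP^2$ be an irreducible cubic and $p$ a smooth point of $C$. There is a holomorphic map $F:\CC^2\to\PP^2$ such that $F(\CC^2)\cap C\subset\{p\}$, the set $F^{-1}(p)$ is a curve or is empty, and $F$ is injective outside this set.
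\end{corollary}

\begin{proof}
Blow up $p$, apply Theorem \ref{existence} to the strict transform of $C$, and blow down.
\end{proof}

\section{Surfaces of positive Kodaira dimension}\label{sec:kodaira}

In this section we prove Theorem \ref{nonexistence}. By Theorem \ref{generaltype} we may assume that $\kb(U)=1$. Suppose that $F:\CC^2\to U$ is injective and holomorphic. For a holomorphic map $G$ into $U$ and a logarithmic $m$-form $\sigma$, we call the function $J$ defined by $G^*\sigma=J\,(d\zeta_1\wedge d\zeta_2)^m$ the \textit{Jacobian} of $G$ with respect to $\sigma$.

We use Iitaka's fibration theorem \cite[Ch.~11]{ii} in the following form. There is a rational map $\pi$ from $U$ onto a smooth projective curve $B$, defined on the complement $U'$ of a finite set, such that:
\begin{itemize}
\item the general fiber of $\pi:U'\to B$ is an elliptic curve or a copy of $\CC^*$;
\item the quotient of two logarithmic $m$-forms is a rational function on $B$.
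\end{itemize}
The surfaces $U$ and $U'$ have the same logarithmic forms. Write $U'=X\setminus\Delta$ as in the introduction, with $\pi$ holomorphic on $X$. Fix an even $m$ and two logarithmic $m$-forms $\sigma_0,\sigma_1$ with nonconstant quotient.

\smallskip
\noindent\textit{Elliptic fibers.} Here Kodaira's argument applies. Each component of $\Delta$ lies in a fiber, so $\sigma_1/\sigma_0$ is constant on it. Hence some nonzero linear combination of $\sigma_0$ and $\sigma_1$ has a pole of order less than $m$ along it. The product of $\sigma_0$ and these combinations is a nonzero $m'$-form $\tau$ whose poles all have order less than $m'$. So $|\tau|^{2/m'}$ is integrable on $U$. Since $F$ is injective, its Jacobian $J$ with respect to $\tau$ satisfies $\int_{\CC^2}|J|^{2/m'}<\infty$. This is impossible for a nonzero entire function.

\smallskip
From now on the general fiber is $\CC^*$. If $v$ is a coordinate on it, the form $dv/v$ is well defined up to sign. In a local coordinate $u$ on $B$, a logarithmic $m$-form is given along the general fibers by
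\begin{equation}\label{split}
\sigma=h(u)\Big(du\wedge\frac{dv}{v}\Big)^m ,
\end{equation}
because the logarithmic $m$-forms on $\CC^*$ are the multiples of $(dv/v)^m$. This defines an $m$-differential $\beta=h(u)\,du^m$ on $B$.

\begin{lemma}\label{poles}
We can choose $m$, $\sigma_0$ and $\sigma_1$ so that the corresponding differentials $\beta_0$ and $\beta_1$ are meromorphic, with poles of order at most $m-1$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be a component of $\Delta$ that maps onto $B$. The pullback of $\beta$ to $\Gamma$ is the Poincar\'e residue of $\sigma$, a section of $m(K_\Gamma+(\Delta-\Gamma)|_\Gamma)$. So it is meromorphic, with poles of order at most $m$. Since $du/u$ pulls back to a form with a simple pole, the same is true of $\beta$ itself.

At each pole of $\beta_0$ or $\beta_1$, some nonzero linear combination of the two has a pole of order less than $m$. Let $\tau$ be the product of the corresponding combinations of $\sigma_0$ and $\sigma_1$. We replace $\sigma_j$ by $\tau\sigma_j$, and $m$ by its new value.
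\end{proof}

Injectivity enters through the next lemma. We write $\BB(p,d)$ for the ball of center $p$ and radius $d$ in $\CC^2$.

\begin{lemma}\label{koebe}
Let $G:\BB(p,d)\to U'$ be injective and holomorphic, with $\pi\circ G$ taking values in the domain of the coordinate $u$. Write $u$ also for $u\circ\pi\circ G$, and let $J$ be the Jacobian of $G$ with respect to the form \eqref{split}. If $|u|\leq\mu$ on the ball and $h(u(p))$ is finite, then
\[
|J(p)|^{1/m}\leq C_0\,|h(u(p))|^{1/m}\,\frac{\mu}{d^2},
\]
where $C_0$ is an absolute constant.
\end{lemma}

\begin{proof}
By continuity we may assume that $G(p)$ lies on a general fiber and that $du(p)\neq0$. Choose unitary coordinates centered at $p$ with $du(p)=\lambda\,d\zeta_1$ and $\lambda>0$. The Cauchy estimates give $\lambda\leq\mu/d$ and
\[
|u-u(p)-\lambda\zeta_1|\leq C\mu|\zeta|^2/d^2\qquad\text{for }|\zeta|\leq d/2 .
\]
Let $\rho=c\lambda d^2/\mu$, with $c$ a small absolute constant. By Rouch\'e's theorem the level set $\{u=u(p)\}$ contains a graph over the disc $|\zeta_2|<\rho$, tangent at $p$ to the $\zeta_2$-axis. The map $G$ sends this graph injectively into one fiber. So $v\circ G$ is a univalent function of $\zeta_2$ without zeros, and Koebe's one-quarter theorem gives $|v'(0)/v(0)|\leq4/\rho$. By \eqref{split},
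\[
|J(p)|^{1/m}=|h(u(p))|^{1/m}\,\lambda\,\Big|\frac{v'(0)}{v(0)}\Big|\leq\frac4c\,|h(u(p))|^{1/m}\frac{\mu}{d^2}. \qedhere
\]
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{nonexistence}]
Let $J_0,J_1$ be the Jacobians of $F$ with respect to the forms of Lemma \ref{poles}, and let $\Lambda=\max(|J_0|,|J_1|)^{1/m}$. We may assume $\Lambda(0)\neq0$. For each integer $n$ let $p_n$ maximize $(n-|\zeta|)^2\Lambda(\zeta)$ on the closed ball of radius $n$, and put
\[
G_n(\zeta)=F(p_n+\rho_n\zeta),\qquad \rho_n=\frac{n-|p_n|}{2}.
\]
The function $\Lambda_n$ associated with $G_n$ is $\rho_n^2\Lambda(p_n+\rho_n\zeta)$. It satisfies $\Lambda_n\leq4\Lambda_n(0)$ on the unit ball, and $\Lambda_n(0)\geq n^2\Lambda(0)/4\to\infty$.

Pass to a subsequence, and exchange $\sigma_0$ and $\sigma_1$ if necessary, so that $\Lambda_n(0)=|J_{0,n}(0)|^{1/m}$. By Montel's theorem we may assume that $J_{0,n}/J_{0,n}(0)$ and $J_{1,n}/J_{0,n}(0)$ converge. On a small ball independent of $n$, we then have $|J_{0,n}|\geq|J_{0,n}(0)|/2$, and $J_{1,n}/J_{0,n}$ stays as close as we wish to a fixed value.

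The function $\sigma_1/\sigma_0$ is a finite map $B\to\PP^1$. Hence, along a further subsequence, $\pi\circ G_n$ maps this small ball, minus finitely many points, into one fixed coordinate disc $\{|u|<1\}$ of $B$. By Lemma \ref{poles} we can arrange that on this disc
\begin{equation}\label{hbound}
|h_0(u)|^{1/m}\leq C|u|^{-1+1/m}.
\end{equation}
By Hartogs' theorem $u\circ\pi\circ G_n$ is holomorphic on the whole small ball. So $\pi$ is defined at every point of its image. After one more rescaling we have injective maps $G_n:\BB(0,1)\to U'$ with
\begin{equation}\label{large}
|u\circ\pi\circ G_n|<1,\qquad \inf_{\BB(0,1)}|J_{0,n}|\to\infty .
\end{equation}

Fix $n$ and let $\mu(r)=\max_{|\zeta|\leq r}|u\circ\pi\circ G_n|$, so that $0<\mu(r)<1$. Let $c=\frac14(1-2^{-1/(2m)})$, and define
\[
r_0=\frac14,\qquad d_j=c\,\mu(r_j)^{1/(2m)},\qquad r_{j+1}=r_j+d_j .
\]
We stop at the first $j$ with $\mu(r_{j+1})\leq2\mu(r_j)$. Until then the numbers $\mu(r_j)$ at least double at each step and stay below $1$. So the process does stop, and the $d_j$ add up to at most $1/4$.

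For this $j$, take $p$ with $|p|=r_j$ at which $\mu=\mu(r_j)$ is attained. On $\BB(p,d_j)$ we have $|u\circ\pi\circ G_n|\leq2\mu$. Lemma \ref{koebe} and \eqref{hbound} give
\[
|J_{0,n}(p)|^{1/m}\leq C_0\,C\,\mu^{-1+1/m}\,\frac{2\mu}{c^2\mu^{1/m}}=\frac{2C_0C}{c^2}.
\]
This bound does not depend on $n$, which contradicts \eqref{large}.
\end{proof}

\section{Curves in the quadric}\label{sec:quadric}

\begin{proof}[Proof of Theorem \ref{quadric}]
Let $C$ have bidegree $(a,b)$, so that its genus is $(a-1)(b-1)$. If the genus is $0$, then $C$ is a section of one of the two rulings. The complement of $C$ and of one fiber of that ruling is isomorphic to $\CC^2$. If the genus is $1$, then $C$ has bidegree $(2,2)$. It is anticanonical, and Theorem \ref{existence} applies. If the genus is at least $2$, then $K+C$ has bidegree $(a-2,b-2)$, with both entries nonnegative and not both zero. Hence the complement of $C$ has $\kb\geq1$, and Theorem \ref{nonexistence} applies.
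\end{proof}

For bidegree $(2,b)$ with $b\geq3$, the complement of $C$ receives holomorphic maps of generic rank two from $\CC^2$, by \cite{bu-lu2}. In this case it is injectivity alone that is obstructed.

\begin{thebibliography}{Bu-Lu2}

\bibitem[Bi]{bi}
G. D. Birkhoff, \emph{The generalized Riemann problem for linear differential equations and the allied problems for linear difference and $q$-difference equations}, Proc. Amer. Acad. Arts Sci. \textbf{49} (1913), 521--568.

\bibitem[Bu-Lu1]{bu-lu1}
G. T. Buzzard and S. S. Y. Lu, \emph{Algebraic surfaces holomorphically dominable by $\CC^2$}, Invent. Math. \textbf{139} (2000), 617--659.

\bibitem[Bu-Lu2]{bu-lu2}
G. T. Buzzard and S. S. Y. Lu, \emph{Double sections, dominating maps, and the Jacobian fibration}, Amer. J. Math. \textbf{122} (2000), 1061--1084.

\bibitem[Ca-Gr]{ca-gr}
J. Carlson and P. Griffiths, \emph{A defect relation for equidimensional holomorphic mappings between algebraic varieties}, Ann. of Math. (2) \textbf{95} (1972), 557--584.

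\bibitem[Gr]{gr}
M. Green, \emph{Holomorphic maps into complex projective space omitting hyperplanes}, Trans. Amer. Math. Soc. \textbf{169} (1972), 89--103.

\bibitem[HKR]{hkr}
G. Huang, F. Kutzschebauch and F. Rong, \emph{Non-Runge Fatou-Bieberbach domains in Stein manifolds with the density property and non-tame families of Stein structures}, arXiv:2603.04903.

\bibitem[Ii]{ii}
S. Iitaka, \emph{Algebraic geometry}, Graduate Texts in Mathematics, vol. 76, Springer, New York, 1982.

\bibitem[IIS]{iis}
M. Inaba, K. Iwasaki and M.-H. Saito, \emph{Dynamics of the sixth Painlev\'e equation}, arXiv:math/0501007.

\bibitem[Jo-Ro1]{jo-ro1}
N. Joshi and P. Roffelsen, \emph{On the Riemann-Hilbert problem for a $q$-difference Painlev\'e equation}, arXiv:1911.05854.

\bibitem[Jo-Ro2]{jo-ro2}
N. Joshi and P. Roffelsen, \emph{On the monodromy manifold of $q$-Painlev\'e VI and its Riemann-Hilbert problem}, Comm. Math. Phys. \textbf{404} (2023), 97--149.

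\bibitem[Ko]{ko}
K. Kodaira, \emph{Holomorphic mappings of polydiscs into compact complex manifolds}, J. Differential Geometry \textbf{6} (1971), 33--46.

\bibitem[Ni]{ni}
Y. Nishimura, \emph{Applications holomorphes injectives de $\CC^2$ dans lui-m\^eme qui exceptent une droite complexe}, J. Math. Kyoto Univ. \textbf{24} (1984), 755--761.

\bibitem[Pu-Sa]{pu-sa}
M. van der Put and M.-H. Saito, \emph{Moduli spaces for linear differential equations and the Painlev\'e equations}, Ann. Inst. Fourier \textbf{59} (2009), 2611--2667.

\bibitem[RSZ]{rsz}
J.-P. Ramis, J. Sauloy and C. Zhang, \emph{Local analytic classification of $q$-difference equations}, Ast\'erisque \textbf{355} (2013).

\bibitem[Ro-Ru]{ro-ru}
J.-P. Rosay and W. Rudin, \emph{Holomorphic maps from $\CC^n$ to $\CC^n$}, Trans. Amer. Math. Soc. \textbf{310} (1988), 47--86.

\bibitem[Sa]{sa}
F. Sakai, \emph{Kodaira dimensions of complements of divisors}, Complex analysis and algebraic geometry, Iwanami Shoten, Tokyo, 1977, 239--257.

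\bibitem[Va]{va}
D. Varolin, \emph{The density property for complex manifolds and geometric structures II}, Internat. J. Math. \textbf{11} (2000), 837--847.

\bibitem[Vi]{vi}
L. R. Vivas, \emph{Fatou-Bieberbach domains as basins of attraction of automorphisms tangent to the identity}, arXiv:0907.2061.

\end{thebibliography}
\end{document}
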